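\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\T}{{\intercal}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}[1]{\mathbf{#1}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{Monotone Pivoting on Totally Unimodular Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known polynomial edge-following algorithms for totally unimodular linear programs are randomized and pivot with respect to perturbed objective functions. We give a deterministic pivot rule for these programs in which every entering variable is improving for the true objective. The number of pivots, degenerate ones included, is polynomial in the dimensions of the matrix. The rule runs in strongly polynomial time and never reads the right-hand side, and the bound holds however the leaving variables are chosen. This extends Orlin's theorem on the primal network Simplex method to all totally unimodular matrices. For an arbitrary integer matrix with $n$ columns and subdeterminants at most $\Delta$, we show that monotone pivoting for any objective reduces to $\mathrm{poly}(n,\Delta)$ problems of maximizing a single variable over a face.
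\end{abstract}

\maketitle

\section{Introduction}

A short path in the graph of a polytope is of use to the Simplex method only if it is \emph{monotone} and a pivot rule can find it. For a $d$-dimensional lattice polytope $\{\bv x: A\bv x\le \bv b\}\subseteq[0,k]^n$, Black \cite{SmallShadows} gave a deterministic shadow pivot rule taking at most $dnk\|A\|_\infty$ non-degenerate steps. He conjectured that a bound polynomial in $d$ and $k$ holds for every $A$, and he recently refuted this already for $k=3$ \cite{BlackMonotone}. Some hypothesis on the matrix is therefore needed.

We ask when a hypothesis on the matrix is all that is needed. The parameter $k$ may be exponential in the input size, and so may the number of degenerate pivots. For network flows, Orlin \cite{Orlin} overcame both obstacles. The natural general setting for his theorem is that of \emph{totally unimodular} matrices, whose polytopes are lattice polytopes for every integral right-hand side. We prove it in that setting.

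Consider a linear program (LP)
\[\max(\bv c^\T\bv x: A\bv x=\bv b,\ \bv x\ge \bv 0),\]
where $A$ is an $m\times n$ integer matrix of rank $m$. Given a basis $B$ and $i\notin B$, let $\bv g^i\in\ker A$ be the vector supported on $B\cup\{i\}$ with $g^i_i=1$. The column $i$ is \emph{$\bv c$-improving} if its reduced cost $\bv c^\T\bv g^i$ is positive, and $B$ is \emph{$\bv c$-optimal} if no column is improving. A \emph{pivot} on $i$ replaces $B$ by $B+i-l$ for some $l$ with $g^i_l<0$. The ratio test selects one such $l$, but we allow an opponent to select any of them. If an improving column has $\bv g^i\ge\bv 0$, then it gives an \emph{unbounded ray}, and the method stops.

\begin{theorem}\label{mainthm:rule}
Let $A$ be totally unimodular and let $\bv c\in\R^n$. There is a deterministic pivot rule that pivots only on $\bv c$-improving columns and reaches a $\bv c$-optimal basis or an unbounded ray in $O(m^{35}n^7\log n)$ pivots. This holds for every starting basis and every choice of leaving columns. The rule does not read $\bv b$, and it runs in strongly polynomial time.
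\end{theorem}

In particular, no perturbation or anti-cycling device is needed. The exponent is far too large for practical use, and we have not tried to optimize it. For polytopes in inequality form we obtain a deterministic bound in which $k$ does not appear.

\begin{cor}\label{cor:ineq}
Let $P=\{\bv x\in\R^d: A\bv x\le\bv b\}$ be a polytope with $A$ totally unimodular. Given a vertex and an objective $\bv c$, a $\bv c$-monotone path of length $d^{O(1)}$ from that vertex to a $\bv c$-maximum can be found in deterministic strongly polynomial time.
\end{cor}

The proof has two independent parts, and the first applies to every integer matrix. A \emph{routine for} an objective $\bv d$ takes a set $F$ of columns and a basis $B\subseteq F$. It pivots on $\bv d$-improving columns of $F$ until none is left or one of them gives an unbounded ray. Thus it optimizes $\bv d$ monotonically over a face. Let $\bv e_j$ denote the $j$th unit vector.

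\begin{theorem}\label{mainthm:reduction}
Suppose that the $m\times m$ subdeterminants of $A$ have absolute value at most $\Delta$. For every $\bv c\in\R^n$, a $\bv c$-optimal basis or an unbounded ray can be reached by $O(n^7\Delta^7\log(n\Delta))$ calls to arbitrary routines for the objectives $\bv e_j$, in such a way that every pivot made by these routines is $\bv c$-improving.
\end{theorem}

For some matrices with large subdeterminants, this reduction already suffices. Recall that a \emph{circuit} of $A$ is a nonzero vector of $\ker A$ with minimal support.

\begin{prop}\label{mainprop:sep}
Given an integer vector $\bv u$ that is orthogonal to no circuit of $A$, there is a deterministic rule that solves the LP with $\mathrm{poly}(n,\Delta,\|\bv u\|_1)$ improving pivots.
\end{prop}

The second part supplies the routines in the totally unimodular case.

\begin{theorem}\label{mainthm:single}
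If $A$ is totally unimodular, then there is a deterministic polynomial time routine for $\bv e_j$ that makes at most $2m^{35}+1$ pivots for every choice of leaving columns.
\end{theorem}

We prove Theorem \ref{mainthm:single} with Seymour's decomposition. The difficulty is that a pivot in one piece of the decomposition can undo the work done in another. We therefore let each piece run its own imaginary Simplex method, which is never restarted. The union of the imaginary bases is only slightly larger than a real basis. Hence a few real pivots suffice to force one of the imaginary methods to advance.

\subsection{Prior Work}

For networks, Goldfarb and Hao \cite{GH} found a polynomial pivot rule for maximum flows. For minimum cost flows, Tarjan \cite{Tarjan} obtained a polynomial bound when pivots may worsen the objective, and a quasi-polynomial bound when they may not. Orlin \cite{Orlin} then obtained a polynomial bound with improving pivots only. For the dual network Simplex method, see \cite{AJ}.

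For general totally unimodular matrices, Dyer and Frieze \cite{DF} gave a randomized polynomial dual Simplex algorithm. Randomized algorithms polynomial in $n$ and $\Delta$ followed in \cite{BGR,DH,EV}. These need far fewer pivots than our rule, but they follow random auxiliary objectives. The bound of Dadush and H\"ahnle \cite{DH} is quoted as a monotone diameter bound in \cite{SmallShadows}, and we do not claim the mere existence of short monotone paths as our contribution. On the deterministic side, Kitahara and Mizuno \cite{KM} bounded the number of non-degenerate steps of Dantzig's rule by a polynomial in $n$ and $\|\bv b\|_1$. Mizuno, Sukegawa and Deza \cite{MSD} used this inside Tardos' algorithm \cite{Tardos}. Their method pivots on auxiliary LPs, which are assumed to be non-degenerate.

Several of our ingredients are adapted from earlier work. Following shadow paths along a flag of faces is the method of \cite{SmallShadows}. Rounding the objective and fixing variables goes back to \cite{Tardos}, and Del Pia and Michini \cite{DPM} used rounding to find non-monotone paths on lattice polytopes. We use shortest augmenting paths as in \cite{EK,GH}, and we simulate an augmentation by pivots as in \cite{Tarjan}. Our strategy for graphs is a least-index rule in the spirit of \cite{Bland,GH}, and our strategy for their duals is a degree argument in the spirit of Balinski \cite{Balinski}. Balanced star decompositions of regular matroids were used by Aprile and Fiorini \cite{AF} to bound extension complexity.

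We do not settle the case of general subdeterminants. By Theorem \ref{mainthm:reduction}, the case of fixed $\Delta$ would follow from the next statement.

\begin{conj}
For each fixed $\Delta$, there is a deterministic polynomial time routine for $\bv e_j$ on all integer matrices with subdeterminants at most $\Delta$.
\end{conj}

\section{Shadow Bounds}

In this section $A$ is any integer matrix as in Theorem \ref{mainthm:reduction}. By Cramer's rule, $|\det A_B|\,\bv g^i$ is an integer vector with entries of absolute value at most $\Delta$. Every procedure stops at once if it meets an unbounded ray, and we do not mention this possibility again.

We follow shadow paths for which both objectives take few values on edge directions. Such a shadow has few edges, but each of them may be the image of a large face. We cross that face with a routine.

\begin{lemma}\label{lem:shadow}
Let $\lambda_0<\lambda_1$, and let $B$ be $(\bv p-\lambda_1\bv d)$-optimal on a set $F$ of columns. By calling a routine for $\bv d$, we may reach a $(\bv p-\lambda_0\bv d)$-optimal basis on $F$. The calls correspond to distinct values $\lambda\in(\lambda_0,\lambda_1]$. Each call makes at least one pivot, and the direction $\bv g$ of each of its pivots satisfies
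\[\bv d^\T\bv g>0\quad\text{and}\quad \bv p^\T\bv g=\lambda\,\bv d^\T\bv g.\]
As $\lambda$ decreases from $\lambda_1$ to $\lambda_0$, the vector $\bv r(\lambda)$ of reduced costs of $\bv p-\lambda\bv d$ at the current basis varies continuously.
\end{lemma}

\begin{proof}
Let $\lambda$ be the largest ratio $\bv p^\T\bv g^i/\bv d^\T\bv g^i$ among the $\bv d$-improving columns of $F$, or $-\infty$ if there is none. The basis stays optimal as the parameter decreases to $\lambda$. If $\lambda\le\lambda_0$, we are done. Otherwise call the routine on the set $F_\lambda\supseteq B$ of columns at which $\bv r(\lambda)$ vanishes. A pivot on a column of reduced cost zero does not change $\bv r(\lambda)$. Afterwards every $\bv d$-improving column lies outside $F_\lambda$, so the next value of $\lambda$ is strictly smaller. Now repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:reduction}]
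We first build a routine for any $\bv d\in\{0,1\}^n$. Start with $F'=B$ and add the other columns of $F$ one at a time. Suppose that the current basis is $\bv d$-optimal on $F'$, and let $j\notin F'$. For large $\lambda_1$, the basis is $(\bv d-\lambda_1\bv e_j)$-optimal on $F'+j$. Apply Lemma \ref{lem:shadow} with $\lambda_0=0$ and a routine for $\bv e_j$. Every pivot has $\bv d^\T\bv g=\lambda g_j>0$. Each $\lambda$ is the ratio of an integer in $[1,n\Delta]$ to an integer in $[1,\Delta]$. Hence the routine for $\bv d$ makes at most $n^2\Delta^2$ calls.

For $\bv c$ we work in phases. Put $K=n\Delta$, so that $\|\bv g^i\|_1\le K$. At the start of a phase, let $\bar{\bv c}$ be the vector of reduced costs of $\bv c$. It agrees with $\bv c$ on $\ker A$. Set
\[\varepsilon=\max_i\bar c_i>0,\qquad \gamma=\frac{\varepsilon}{4K^2\Delta},\qquad \lambda_0=\frac{\varepsilon}{4K}.\]
Round the entries of $\bar{\bv c}$ down to multiples of $\gamma$ to obtain $\bv p$, and let $\bv d$ be the indicator vector of the nonbasic columns. The basis is $(\bv p-\varepsilon\bv d)$-optimal. The phase consists of applying Lemma \ref{lem:shadow} with $\lambda_1=\varepsilon$. Each pivot has $\bv d^\T\bv g\ge1/\Delta$, and therefore
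\[\bv c^\T\bv g\ge\bv p^\T\bv g-K\gamma>\lambda_0/\Delta-K\gamma=0.\]
Thus every pivot is $\bv c$-improving. Each $\lambda/\gamma$ is a positive fraction of value at most $4K^2\Delta$ and denominator at most $K$. So the phase calls the routine for $\bv d$ at most $4K^4\Delta$ times. At its end, the reduced costs of $\bv c$ differ from $\bv r(\lambda_0)\le\bv 0$ by at most $K\lambda_0+K\gamma\le\varepsilon/2$. Hence each phase at least halves $\varepsilon$.

It remains to count the phases. Call $i$ \emph{dead} if $\bar c_i<-8K\varepsilon$ at the start of a phase. The entries of $\bv r(\varepsilon)$ are within $2\varepsilon$ of those of $\bar{\bv c}$, and the entries of $\bv r(\lambda)$ have slope at most $K$ in absolute value. So $\bv r(\lambda)$ and the next vector of reduced costs of $\bv c$ both stay within $4K\varepsilon$ of $\bar{\bv c}$. It follows that a dead column never enters the basis and remains dead.

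Let $\bv g$ be the direction with $\bv c^\T\bv g=\varepsilon$ at the start of some phase. No column in its support is dead at that time. Let $\bar{\bv c}'$ and $\varepsilon'$ be the data more than $\log_2(8K^2)$ phases later. Since $(\bar{\bv c}')^\T\bv g=\varepsilon$, some $i\in\supp(\bv g)$ has $|\bar c'_i|\ge\varepsilon/K>8K\varepsilon'$. As $\bar c'_i\le\varepsilon'$, this column has died. Thus there are $O(n\log K)$ phases, and multiplying the three bounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop:sep}]
By Theorem \ref{mainthm:reduction}, it suffices to give a routine for $\bv e_j$. Let $\bv d$ indicate the nonbasic columns, and put $\bv q=\bv u+(\Delta\|\bv u\|_1+1)\bv d$. Then $\bv q$ is orthogonal to no circuit, and the basis is $(-\bv q)$-optimal. Run the procedure of Lemma \ref{lem:shadow} for $-\bv q-\lambda\bv e_j$ as $\lambda$ goes from $0$ to $-\infty$. Every kernel vector supported on $F_\lambda$ satisfies $\bv q^\T\bv g=-\lambda g_j$. If these vectors formed a space of dimension at least $2$, then one of them would be a circuit with $g_j=0$, and hence with $\bv q^\T\bv g=0$. So $F_\lambda$ has one nonbasic column, and one pivot serves as the call. By Cramer's rule there are $O(\Delta^2\|\bv q\|_1)$ values of $\lambda$.
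\end{proof}

\section{Maximizing a Single Variable}

Call a finite family of vectors \emph{unimodular} if, whenever a member lies in the span of linearly independent members, its coefficients lie in $\{0,\pm1\}$. The columns of a totally unimodular matrix form such a family. The property survives negating or duplicating members. It also survives taking \emph{minors}, that is, deleting members and passing to the quotient by the span of others. The matroid of a unimodular family is regular. We use the following standard facts \cite{Oxley,Schrijver}.
\begin{itemize}
\item (Camion) If the matroid is graphic, respectively cographic, then the linear dependencies of the family are exactly the circulations, respectively the potential differences, of a directed graph whose arcs are the members.
\item (Heller) A regular matroid of rank $j$ has at most $j(j+1)/2$ parallel classes. Dually, one of corank $j$ has at most that many series classes.
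\item (Tutte) A regular matroid on at most eight elements is graphic.
\end{itemize}
We identify indices with the vectors that they label.

\begin{defn}
Let $E\cup\{\bv t\}$ be a unimodular family spanning a space $V$. A \emph{position} of the \emph{exchange game} is a set $H\subseteq E$ such that $H+\bv t$ is a basis of $V$. In a \emph{move}, the player chooses $e\in E$ such that $H+e$ is a basis and $e$ has a positive coefficient in the expansion of $\bv t$. The opponent then removes some $l\in H$ with a negative coefficient, giving the position $H+e-l$. The game ends when either of them has no choice available. The \emph{length} of a strategy is the largest number of moves that it can make from any position.
\end{defn}

Suppose that $j\in B$, and let $-\bv t$ be column $j$ of $A$. With $E=F-j$ and $H=B-j$, the moves are exactly the $\bv e_j$-improving columns, and the opponent's choices are exactly the possible leaving columns. So a strategy is a routine for $\bv e_j$. We will reduce the game to the following special case.

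\begin{defn}
Let $P\cup D\cup\{\bv t\}$ be a unimodular family in which $P$ is independent and has sum $\bv t$. The \emph{path game} $(P,D,\bv t)$ is the exchange game on the images of $P$ and $\bv t$ modulo $\spn D$. Its \emph{size} is $|P|$. Its \emph{nullity} is $|P|-|H|$, which is the same for all positions $H$. If $\bv t\in\spn D$, then there are no positions and the length is $0$.
\end{defn}

In a path game the player always has a move. Indeed, the linear function that vanishes on $H\cup D$ and equals $1$ at $\bv t$ is positive somewhere on $P$.

A \emph{representation} is a vector $\bv z\in\R^E$ with independent support such that $\bv t=\sum_e z_e\,e$. Its entries lie in $\{0,\pm1\}$.

\begin{lemma}\label{lem:force}
Let $H$ be a position, and let $\bv z$ be a representation whose positive support $P$ satisfies $|P\setminus H|\le j$. Suppose that every path game of nullity at most $j$ whose family is a minor of $H\cup\supp(\bv z)\cup\{\bv t\}$ has a strategy of length at most $\tau$. Then in at most $j\tau$ moves, all choosing elements of $P$, the player can end the game or reach a position that omits some $l$ with $z_l=-1$.
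\end{lemma}

\begin{proof}
We may assume that $H$ contains the negative support of $\bv z$. Modulo that support, $P$ is independent and has sum $\bv t$. So taking the quotient by all of $D=H\setminus P$ gives a path game of nullity $|P\setminus H|\ge 1$, in which $H\cap P$ is a position. Its moves are moves of the original game, with the same coefficients on $P$. Follow its strategy for as long as the opponent removes elements of $P$. Within $\tau$ moves, the opponent has no choice or removes some $l\in D$. If $z_l=-1$, we are done. Otherwise $z_l=0$ and $|P\setminus H|$ has dropped by one, and we repeat.
\end{proof}

The main work is to prove the following bound.

\begin{prop}\label{prop:path}
Every path game of size $s\ge1$ has a strategy of length less than $2s^{32}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm:single}]
If $j$ is nonbasic, pivot on it. Then play the exchange game in rounds. In each round, choose $\bv z$ minimizing $\|\bv z\|_1$ subject to $\bv t=\sum z_e\,e$ and $z_e\ge0$ for $e\notin H$. If there is no such vector, then the player has no move. Otherwise a basic optimal solution is a representation, so the optimal value $\rho$ lies in $\{1,\dots,m\}$. Apply Lemma \ref{lem:force} to it. By Proposition \ref{prop:path}, this takes at most $2m^{33}$ moves.

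By LP duality, there is a linear function $y$ with $y(\bv t)=\rho$, $y\le1$ on $E$, and $y\ge-1$ on $H$. Every optimal $\bv z$ has $y(e)=z_e$ on its support. So the elements entering $H$ have $y(e)=1$, the function $y$ stays dual feasible, and $\rho$ never decreases. Keep the same $y$ while $\rho$ is unchanged. Then $\{e\in H: y(e)=-1\}$ gains no element, and it loses one in each round that does not end the game. Hence there are at most $m$ rounds for each value of $\rho$, and at most $2m^{35}$ moves in all. The running time is treated in Section \ref{subsec:imp}.
\end{proof}

\subsection{Tame Games}

Call a regular matroid \emph{tame} if it is graphic, or cographic, or each of its circuits meets at most six series classes. Each of these properties passes to minors.

\begin{lemma}\label{lem:tame}
Let $(P,D,\bv t)$ be a path game of nullity $j$. If the matroid of $P\cup D\cup\{\bv t\}$ is tame, or if $j\le3$, then the game has a strategy of length at most $j^2$.
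\end{lemma}

\begin{proof}
Suppose first that the matroid is cographic, and let the arc $(v,v')$ represent $-\bv t$. The circuit $\sum_{e\in P}e-\bv t=\bv 0$ is a directed cut. Passing to the quotient by $D$ deletes the arcs of $D$, after which no arc enters $v$. In a position $H$, the $j$ arcs of $P\setminus H$ form a maximal forest. Choose the first arc $e$ on its path from $v$ to $v'$. Let $S$ be the component of $v$ in the forest without $e$. The expansion of $\bv t$ in $H+e$ is $+1$ on arcs leaving $S$ and $-1$ on arcs entering $S$. So $e$ is a move, and the arc removed by the opponent is not incident to $v$. The degree of $v$ in the forest drops, and there are at most $j$ moves.

In all other cases, the matroid $N$ of $P+\bv t$ modulo $D$ is graphic. Indeed, it is either a minor of a graphic matroid or has at most six series classes. For $j\le 3$ this follows from Heller's bound, since $N$ has corank $j$. With at most six classes, $N$ is a series extension of a regular matroid on at most six elements, which is graphic.

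Take a connected directed graph for $N$. Since $P$ has sum $\bv t$, its arcs form an Euler trail $e_1,\dots,e_s$, where $e_i=(v_{i-1},v_i)$ and $\bv t$ is an arc $(v_0,v_s)$. A position is a spanning forest with two components, one containing $v_0$ and the other, $T$, containing $v_s$. The player chooses $e_h$ for the least $h$ with $v_h\in T$. This gives a spanning tree, which we root at $v_0$. The expansion of $\bv t$ is the signed tree path from $v_0$ to $v_s$.

We claim that each chosen arc $e_i$ stays in the tree, and that the set $W_i$ of vertices below it contains none of $v_0,\dots,v_{i-1}$. This holds when $e_i$ is chosen. It implies that $e_i$ points away from the root, so its coefficient is nonnegative and it cannot be removed. Suppose that the opponent removes $l$, cutting off the set $T$, and that the player adds $e_h$.
\begin{itemize}
\item If $l$ is below $e_i$, then $W_i$ does not grow.
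\item If $l$ is above $e_i$, then $v_{i-1}\in T$. So $h\le i-1$ and $v_h\notin W_i$, and $W_i$ is unchanged.
\item Otherwise $W_i$ changes only if $v_{h-1}\in W_i$, in which case it becomes $W_i\cup T$. Then $h>i$, so $T$ contains none of $v_0,\dots,v_{i-1}$.
\end{itemize}
This proves the claim. Elements of $P$ in one series class have equal coefficients in every dependency. So once one of them is chosen, all of them are in the tree and none is ever removed. Each class is thus chosen at most once, and Heller's bound applies.
\end{proof}

\subsection{Combining Games}

Let $G=(P,D,\bv t)$ be a path game. Take partitions $P=P_0\cup\dots\cup P_k$ and $D=D_0\cup\dots\cup D_k$, where $k\ge1$ and $P_1,\dots,P_k$ are nonempty. For $i\ge1$, let $\bv t_i$ be the sum of $P_i$. Suppose that the family remains unimodular when the $\bv t_i$ are added. We then have path games
\[G_0=(P_0\cup\{\bv t_1,\dots,\bv t_k\},D_0,\bv t)\qquad\text{and}\qquad G_i=(P_i,D_i,\bv t_i)\quad(1\le i\le k).\]
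Let $W_i$ be the span of the family of $G_i$. For a game equipped with a strategy, write $\ell$ for one plus its length.

\begin{lemma}\label{lem:combine}
Suppose that each $W_i$ with $i\ge1$ meets the sum of the other spaces $W_0,\dots,W_k$ in dimension at most $2$. Suppose also that either $k=1$ or the following holds:
\begin{itemize}
\item[$(*)$] If $U\subseteq P$ and $U\cap P_i$ is independent modulo $D_i$ for all $0\le i\le k$, then the matroid of $U+\bv t$ modulo $D$ is tame.
\end{itemize}
Then strategies for $G_0,\dots,G_k$ yield a strategy for $G$ with
\[\ell(G)\le(2k+1)^3\sum_{i=0}^k\ell(G_i).\]
\end{lemma}

\begin{proof}
We play one imaginary copy of each $G_i$ and act as its opponent. Its state is a set $B_i$ of elements of its path that forms a basis of $W_i/\spn D_i$, with the opponent about to choose. Put $U=P\cap\bigcup_iB_i$. We maintain $H\subseteq U$ for the real position $H$. Initially this is arranged by extending each $H\cap P_i$ to a basis. By the dimension hypothesis,
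\[|U|\le\sum_{i=0}^k(\dim W_i-\rk D_i)\le\rk(P\cup D)+2k-\rk D=|H|+2k+1.\]

Let $\bv z^i$ be the expansion of the target of $G_i$ in $B_i$. Define $\bv w\in\R^U$ by
\[w_e=z^0_e\quad(e\in U\cap P_0),\qquad w_e=z^0_{\bv t_i}\,z^i_e\quad(e\in B_i,\ i\ge1),\]
where $z^0_{\bv t_i}=0$ if $\bv t_i\notin B_0$. Then $\bv t=\sum w_e\,e$ modulo $D$. By Carath\'eodory's theorem, $G$ has a representation $\bv z$ whose nonzero entries agree in sign with $\bv w$. Apply Lemma \ref{lem:force} to $\bv z$. The path games that arise have nullity at most $2k+1$, and Lemma \ref{lem:tame} applies to them. So in at most $(2k+1)^3$ real moves, all inside $U$, we end $G$ or obtain $l\in U\setminus H$ with $w_l<0$.

In the latter case we advance one imaginary game as follows.
\begin{itemize}
\item If $l\in P_0$, remove $l$ in $G_0$.
\item If $l\in P_i$ with $i\ge 1$ and $z^0_{\bv t_i}=1$, remove $l$ in $G_i$.
\item If $l\in P_i$ with $i\ge 1$ and $z^0_{\bv t_i}=-1$, remove $\bv t_i$ in $G_0$.
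\end{itemize}
In each case the removed element has a negative coefficient. So the result is a position of that game, and its strategy answers with a move that restores a basis. The only element that can leave $U$ is $l$, so $H\subseteq U$ still holds. Now repeat with the new $\bv w$.

No imaginary game is restarted, so there are at most $\sum_i(\ell(G_i)-1)$ advances. Lemma \ref{lem:force} is applied at most once more than that. Since $k\ge1$, the bound follows.
\end{proof}

\subsection{Star Decompositions}

A \emph{triangle} is a circuit with three members. A \emph{port} of a unimodular family is the zero space, a line spanned by a member, or a plane spanned by a triangle. A \emph{split} is a pair of proper subspaces of the span of the family that together contain all members and intersect in a port. We use Seymour's theorem in the following form. Here $R_{10}$ is the exceptional regular matroid on ten elements, all of whose circuits have four or six elements.

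\begin{theorem}[Seymour \cite{Seymour}; see also \cite{Oxley,Schrijver,Truemper}]\label{thm:seymour}
\leavevmode
\begin{enumerate}
\item If the spans of two unimodular families intersect in a port given by members common to both, then their union is unimodular.
\item Suppose that the matroid of a unimodular family, with loops and parallel copies removed, is not graphic, cographic or $R_{10}$. Then one can add at most three vectors so that the family remains unimodular and has a split. The vectors and the split can be found in polynomial time.
\end{enumerate}
\end{theorem}

Part (1) says that $1$-, $2$- and $3$-sums preserve total unimodularity. Part (2) says that the simplified matroid is such a sum of regular matroids. The added vectors are the elements along which the sum is taken. Both subspaces are proper because the matroid is simple and each side of a $3$-sum has at least four elements.

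\begin{lemma}\label{lem:star}
Let $(P,D,\bv t)$ be a path game of size $s\ge1$ whose family spans $V$, and put $C=P+\bv t$. After enlarging the unimodular family, there are subspaces $V_0,\dots,V_q$ spanned by members, and a partition of $C\cup D$ into sets $X_i\subseteq V_i$, with the following properties.
\begin{enumerate}
\item For $i\ge1$, the space $\Lambda_i=V_i\cap V_0$ is a port, and $V/V_0=\bigoplus_{i\ge1}V_i/\Lambda_i$.
\item For $i\ge1$, we have $|X_i\cap C|\le(s+1)/2$.
\item Let $R$ be any family of members lying in $V_0$, possibly negated or repeated, and let $I_i$ be an independent set of members in $V_i$ for each $i\ge1$. Then the matroid of $R\cup I_1\cup\dots\cup I_q$ is tame.
\item Let $i\ge1$ with $X_i\cap C\ne\emptyset$. Whichever of $C\cap X_i$ and $C\setminus X_i$ does not contain $\bv t$ has, up to sign, a member lying in $\Lambda_i$ as its sum.
\end{enumerate}
\end{lemma}

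\begin{proof}
Call the members in $V_0$ the \emph{root}, and call $V_1,\dots,V_q$ the \emph{branches}. Start with $V_0=V$ and no branches. Suppose that the root has a split, possibly after an enlargement from Theorem \ref{thm:seymour}(2). By Theorem \ref{thm:seymour}(1), the whole family remains unimodular. Every port of the root lies in one side of the split, because two members of any triangle do. Assign each branch, through its port, and each element of $X_0$ to a side containing it. One side receives at most half of $C$. Merge that side and its branches into a single branch, and let the other side be the new $V_0$. This preserves (1) and (2) and lowers $\dim V_0$. So we reach a root that is graphic, cographic or $R_{10}$, up to loops and parallel copies.

For a cographic root that is not graphic, we continue a little further. Its simplification is the bond matroid of a $3$-edge-connected graph, and its triangles are the $3$-edge cuts. If both shores of such a cut contain a cycle, then the edges meeting each shore span the two sides of a split, and we proceed as before. Otherwise one shore is a tree, and by $3$-edge-connectivity it is a single vertex. So we may assume that every triangle is the star of a vertex. If two branches have the same $2$-dimensional port $\Lambda$, merge them if (2) allows it. If not, take $\Lambda$ as the new $V_0$, with these two branches and a third branch containing everything else. Then (2) holds and the root is graphic. Thus, in the cographic case, distinct branches with $2$-dimensional ports sit at distinct vertices of degree three.

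For (3), extend each $I_i$ to a basis of $V_i$, and enlarge $R$ to contain the whole root and private copies of the members defining each port. By (1), all dependencies are generated by those of $R$ and by the expansions of the port members in the bases $I_i$. For a triangle $\bv u_1+\bv u_2+\bv u_3=\bv 0$, the three coefficients of an element of $I_i$ are all zero or are a permutation of $(1,-1,0)$. So, apart from coloops, $I_i$ forms a subdivided claw on the three corners of the triangle, possibly with one leg of length zero. For a $1$-dimensional port, it forms a path parallel to the port member. There are three cases.
\begin{itemize}
\item If the root is graphic, then attaching these claws and paths gives a graph.
\item If the root is $R_{10}$, then there are no triangles. A circuit is a loop, consists of two parallel paths, or arises from a circuit of $R_{10}$ by replacing elements with paths. Here single elements count as paths. So it meets at most six series classes.
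\item If the root is cographic, then its dependencies are generated by the vertex stars. Split the vertex of each triangle port into three vertices, one for each $\bv u_r$. Add each element of $I_i$ as an arc on these vertices whose incidence vector is minus its coefficient vector, using a loop if this is zero. The three new stars are the three expansions, and their sum is the old star. A $1$-dimensional port is treated in the same way, at a vertex of degree two between two copies of its member. So the matroid is cographic.
\end{itemize}

For (4), let $\bv v$ be the sum in question. By (2), both $C\cap X_i$ and $C\setminus X_i$ are nonempty. Since $C$ is a circuit, their spans meet exactly in the line $\R\bv v$, which lies in $\Lambda_i$. We claim that this line contains a nonzero member. This is clear if $\dim\Lambda_i=1$. Otherwise one of the two spans meets $\Lambda_i$ exactly in $\R\bv v$. Modulo that span, the triangle of $\Lambda_i$ becomes three vectors in some set $\{\bv 0,\pm\bv a\}$ with sum zero. So one of them vanishes, proving the claim. Finally, $\bv v$ is a sum of independent members, so by unimodularity the member on $\R\bv v$ is $\pm\bv v$.
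\end{proof}

Detaching all branches at once would cost a factor polynomial in $q$ at each level of the recursion, which gives only a quasi-polynomial bound. We instead detach them in groups of rapidly increasing size. Then only the small branches pay a large factor.

\begin{proof}[Proof of Proposition \ref{prop:path}]
We show that $\ell(G)\le2s^{32}$ by induction on $s$. For $s\le2$, use Lemma \ref{lem:tame}. For $s\ge3$, apply Lemma \ref{lem:star}, and note that $(s+1)/2\le2s/3$.

Suppose first that $\bv t$ is assigned to a branch $X_i$. Apply Lemma \ref{lem:combine} with $k=1$, taking $P_0=P\cap X_i$ and $D_0=D\cap X_i$. Its hypotheses hold by parts (1) and (4) of Lemma \ref{lem:star}. At the cost of a factor $27$, this replaces $G$ by a game of size at most $2s/3$ and a game $G^{(0)}$. The target of $G^{(0)}$ lies in the root, and its other elements come from $X_0$ and the remaining branches. If instead $\bv t\in X_0$, put $G^{(0)}=G$.

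Number the remaining branches that meet $P$ so that the sizes $s_i=|P\cap X_i|$ are non-increasing. Then $s_1\le2s/3$ and $s_i\le s/i$. Group their indices as
\[J_0=\{1\},\qquad J_h=\{i: 2^{2^{h-1}}\le i<2^{2^h}\}\quad(h\ge1).\]
For each nonempty $J_h$ in turn, apply Lemma \ref{lem:combine} to $G^{(h)}$. The detached parts are $P\cap X_i$ and $D\cap X_i$ for $i\in J_h$, and we let $G^{(h+1)}$ be the resulting game $G_0$. Again, parts (1) and (4) give the dimension hypothesis and unimodularity.

To check $(*)$, let $U$ be as in that condition. For every branch still present, whether or not it belongs to $J_h$, the set $U\cap X_i$ is independent modulo $D\cap X_i$. Together with a basis of $D\cap X_i$, it forms an independent set $I_i$. All other elements, including the target and the sums that replaced earlier branches, lie in the root. So the matroid in $(*)$ is a minor of a tame matroid by part (3). The same argument and Lemma \ref{lem:tame} show that the last game, whose path lies entirely in the root, has $\ell\le1+s^2$.

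The factor paid at step $h$ is $(2|J_h|+1)^3\le2^{6\cdot2^h}$. So branch $1$ pays a factor $27$. A branch $i\in J_h$ with $h\ge1$ pays at most $2^{12\cdot2^h}\le i^{24}$ in total, and the last game pays at most $s^{24}$. By induction,
\begin{align*}
\ell(G)&\le27\Big(28\cdot2(2s/3)^{32}+\sum_{i\ge2}i^{24}\cdot2(s/i)^{32}+s^{24}(1+s^2)\Big)\\
&\le2s^{32}\cdot27\Big(28(2/3)^{32}+\sum_{i\ge2}i^{-8}+3^{-6}\Big).
\end{align*}
The last bracket is less than $0.006$, so $\ell(G)\le 2s^{32}$.
\end{proof}

\subsection{Implementation}\label{subsec:imp}

All of these strategies run in polynomial time. The splits and the graphs representing the tame pieces can be found in polynomial time \cite{Schrijver,Truemper}. A game of size $s\ge3$ creates recursive games of size at most $(s+1)/2$ each and of total size at most $s+1$. So the recursion has polynomially many games. Each of them is played only once, and the proof of Proposition \ref{prop:path} bounds both its moves and its imaginary advances by $2s^{32}$. The remaining work consists of linear algebra and of LPs whose data lie in $\{0,\pm1\}$. This completes the proof of Theorem \ref{mainthm:single}.

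\begin{proof}[Proof of Theorem \ref{mainthm:rule} and Corollary \ref{cor:ineq}]
Use the routines of Theorem \ref{mainthm:single} in Theorem \ref{mainthm:reduction} with $\Delta=1$. Neither argument refers to $\bv b$ or restricts the leaving column, and together they give the stated number of pivots.

The objective is used only to compute reduced costs and to round them. Dead columns never enter the basis, so they may be discarded before rounding. The other reduced costs have absolute value $O(n^3\gamma)$ and can be rounded by binary search. So the rule uses polynomially many arithmetic operations and comparisons, on numbers of polynomial size when the input is rational.

For the corollary, discard zero rows and keep only the strongest inequality for each distinct row. By Heller's bound, at most $d^2+d$ inequalities remain. Write $A$ as a nonsingular $d\times d$ block $A_1$ above a block $A_2$. Passing to slack variables identifies $P$ with a polytope in standard form whose matrix $[-A_2A_1^{-1}\mid I]$ is totally unimodular. Run the rule from any basis of the given vertex. Its non-degenerate pivots trace the required monotone path.
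\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} M.~Aprile and S.~Fiorini, \emph{Regular matroids have polynomial extension complexity}, Math. Oper. Res. \textbf{47} (2022).

\bibitem{AJ} R.~D. Armstrong and Z.~Jin, \emph{A new strongly polynomial dual network simplex algorithm}, Math. Program. \textbf{78} (1997).

\bibitem{Balinski} M.~L. Balinski, \emph{The Hirsch conjecture for dual transportation polyhedra}, Math. Oper. Res. \textbf{9} (1984).

\bibitem{SmallShadows} A.~E. Black, \emph{Small shadows of lattice polytopes}, arXiv:2204.09129 (2022).

\bibitem{BlackMonotone} A.~E. Black, \emph{Monotone diameters of lattice polytopes}, arXiv:2609.08647 (2026).

\bibitem{Bland} R.~G. Bland, \emph{New finite pivoting rules for the simplex method}, Math. Oper. Res. \textbf{2} (1977).

\bibitem{BGR} T.~Brunsch, A.~Gro{\ss}wendt, and H.~R\"oglin, \emph{Solving totally unimodular LPs with the shadow vertex algorithm}, STACS 2015.

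\bibitem{DH} D.~Dadush and N.~H\"ahnle, \emph{On the shadow simplex method for curved polyhedra}, Discrete Comput. Geom. \textbf{56} (2016).

\bibitem{DPM} A.~Del Pia and C.~Michini, \emph{Short simplex paths in lattice polytopes}, Discrete Comput. Geom. \textbf{67} (2022).

\bibitem{DF} M.~Dyer and A.~Frieze, \emph{Random walks, totally unimodular matrices, and a randomised dual simplex algorithm}, Math. Program. \textbf{64} (1994).

\bibitem{EK} J.~Edmonds and R.~M. Karp, \emph{Theoretical improvements in algorithmic efficiency for network flow problems}, J. ACM \textbf{19} (1972).

\bibitem{EV} F.~Eisenbrand and S.~Vempala, \emph{Geometric random edge}, Math. Program. \textbf{164} (2017).

\bibitem{GH} D.~Goldfarb and J.~Hao, \emph{A primal simplex algorithm that solves the maximum flow problem in at most $nm$ pivots and $O(n^2m)$ time}, Math. Program. \textbf{47} (1990).

\bibitem{KM} T.~Kitahara and S.~Mizuno, \emph{A bound for the number of different basic solutions generated by the simplex method}, Math. Program. \textbf{137} (2013).

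\bibitem{MSD} S.~Mizuno, N.~Sukegawa, and A.~Deza, \emph{A primal-simplex based Tardos' algorithm}, Oper. Res. Lett. \textbf{43} (2015).

\bibitem{Orlin} J.~B. Orlin, \emph{A polynomial time primal network simplex algorithm for minimum cost flows}, Math. Program. \textbf{78} (1997).

\bibitem{Oxley} J.~Oxley, \emph{Matroid Theory}, second ed., Oxford University Press, 2011.

\bibitem{Schrijver} A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986, Chapters 19--21.

\bibitem{Seymour} P.~D. Seymour, \emph{Decomposition of regular matroids}, J. Combin. Theory Ser. B \textbf{28} (1980).

\bibitem{Tardos} \'E.~Tardos, \emph{A strongly polynomial algorithm to solve combinatorial linear programs}, Oper. Res. \textbf{34} (1986).

\bibitem{Tarjan} R.~E. Tarjan, \emph{Efficiency of the primal network simplex algorithm for the minimum-cost circulation problem}, Math. Oper. Res. \textbf{16} (1991).

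\bibitem{Truemper} K.~Truemper, \emph{A decomposition theory for matroids. V. Testing of matrix total unimodularity}, J. Combin. Theory Ser. B \textbf{49} (1990).

\end{thebibliography}

\end{document}
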